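\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Exponential Growth of the Vorticity Gradient]{The Vorticity Gradient
of a Smooth Euler Flow near Hill's Vortex Grows Exponentially}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q31, 76B47, 76E30}
\keywords{Euler equations, hyperbolic stagnation point, Lyapunov exponent,
small scale creation}

\begin{abstract}
We consider smooth axisymmetric Euler flows without swirl in $\R^3$ whose
vorticity is compactly supported, of one sign, and close to that of Hill's
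vortex. For an open and dense set of them the vorticity gradient grows
exponentially for all time, with a lower bound set by the Lyapunov exponent of
the vortex. On the two-torus we obtain exponential growth in two weaker senses:
in the worst case over small smooth perturbations of any steady state with a
hyperbolic point, and in the mean for smooth Gaussian data.
\end{abstract}
\maketitle

\section{Introduction}

Shvidkoy and Latushkin \cite{SL} showed that a steady flow on $\T^2$ with
maximal Lyapunov exponent $\Lambda>0$ has the band $|\re\alpha|\le\Lambda$ as
its essential spectrum, when vorticity is measured in $H^1$. Behind this lies a
nonlinear question. Does a hyperbolic stagnation point make the vorticity
gradient of a \emph{smooth} solution grow exponentially \emph{for all time},
with no help from a boundary? We show that it does for compactly supported,
globally regular flows in $\R^3$ (Theorem~\ref{T1}). On $\T^2$ we fall short of
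this. Theorems~\ref{T2} and~\ref{T3} give exponential growth for families of
smooth solutions, but we do not construct a single smooth solution on $\T^2$
that grows exponentially forever.

In dimension two the gradient can grow double exponentially at a boundary
\cite{KS}. On $\T^2$, exponential growth is known for $C^{1,\alpha}$ vorticity,
and for the Hessian of smooth vorticity \cite{Z}. For the gradient of smooth
vorticity there are superlinear lower bounds on $\T^2$ and, with compact
support, on $\R^2$ \cite{D1,JYZ}. See also \cite{D2} for finite times and
\cite{AS} for generic unboundedness. On $\R^2$, Chen and Zhang \cite{CZ} come
just short of exponential growth with finite energy, and reach double
exponential growth in a class of merely bounded vorticities. In dimension three,
flows independent of one coordinate can grow exponentially because one velocity
component is a passive scalar \cite{Y}, but they have infinite energy in $\R^3$.
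Singularity formation is studied in \cite{ABC}; it cannot occur in the class
considered here. Near Hill's vortex, Choi and Jeong \cite{CJ} proved linear
filamentation. Do \cite{Do} showed that growth on the symmetry axis is at most
exponential. We know of no earlier global solution in $\R^2$ or $\R^3$, with
vorticity in $C_c^\infty$, for which exponential growth of the gradient has been
published.

We write $x=(x_1,x_2,z)\in\R^3$, $r=(x_1^2+x_2^2)^{1/2}$ and $e=(0,0,1)$. An
axisymmetric flow without swirl has vorticity $\omega=\xi\cdot(-x_2,x_1,0)$,
where $\xi=\xi(t,r,z)$, and the Euler equations become
\[
\partial_t\xi+u\cdot\nabla\xi=0,\qquad
u(x)=\frac1{4\pi}\int\frac{\omega(x')\times(x-x')}{|x-x'|^3}\,dx'.
\]
Hill's vortex is $\xi=\one_B$, where $B$ is the unit ball. It travels with
velocity $We$, $W=2/15$. In the frame moving with it, the velocity field $V$ is
\begin{equation}\label{Hill}
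\frac{V_r}{r}=\frac z5\min(1,|x|^{-5}),\qquad
V_z=\begin{cases}\frac15(1-2r^2-z^2),&|x|\le1,\\
-W(1-|x|^{-3})-\frac15r^2|x|^{-5},&|x|\ge1.\end{cases}
\end{equation}
The front pole $x=e$ is a hyperbolic stagnation point, with exponents
$1/5,1/5,-2/5$.

The difficulty is that the small scales created at a hyperbolic point act back
on it. Stability theorems control the perturbation only in Lebesgue norms, and
these norms do not control $\nabla u$. Our approach uses just one entry of
$\nabla u$, the radial rate $u_r/r$, which \emph{is} controlled by Lebesgue
norms of $\xi$. This estimate is a standard tool for global regularity
\cite{SY,AHK}. Together with Choi's stability theorem \cite{C}, it shows that
particles near the front pole leave the axis exponentially fast at all times. A
thin material cylinder around the axis is therefore flattened into a disc.
Conservation of volume makes the disc exponentially thin, while $\xi$ takes
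different values on its two faces. Combining stability with a volume count near
a saddle is an idea of Denisov \cite{D1}. A frame with nearly constant speed is
used for the same purpose in \cite{JYZ}.

Throughout, $\|\cdot\|_p$ is the $L^p$ norm. Vorticities on
$\T^2=\R^2/2\pi\mathbb Z^2$ have mean zero, and $\curl^{-1}w$ is the divergence
free field with mean zero and curl $w$. The notation $a\lesssim b$ means
$a\le Cb$, with $C$ independent of time.

\section{Results}

For $M\ge1$ and $\delta>0$, let $\mathcal U(M,\delta)$ be the set of
axisymmetric $\xi_0\in C_c^\infty(\R^3)$ with
\[
0\le\xi_0\le M,\qquad\int(1+r^2)\,|\xi_0-\one_B|\,dx<\delta .
\]
We use the following known facts.
\begin{enumerate}
\item[(i)] Each $\xi_0\in\mathcal U(M,\delta)$ generates a global smooth
axisymmetric solution \cite{UY,MB}.
\item[(ii)] Given $M$ and $\eta>0$, there is $\delta>0$ such that for every
$\xi_0\in\mathcal U(M,\delta)$ and $t\ge0$ there is $\tau(t)\in\R$ with
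$\|\xi(t)-\one_{B+\tau(t)e}\|_1\le\eta$. This is part of the main theorem of
\cite{C}. The smallness in $L^2$ assumed there follows from our bounds in $L^1$
and $L^\infty$.
\item[(iii)] On $\T^2$, smooth solutions are global and depend continuously on
their data. For $0<s\le1/2$,
$\|\curl^{-1}w\|_{C^1}\lesssim\|w\|_\infty\log(1/s)+s\|\nabla w\|_\infty$
\cite{MB}.
\item[(iv)] If a smooth steady flow $u$ on $\T^2$ has maximal Lyapunov exponent
$\Lambda>0$, then $Du(y)$ has eigenvalues $\pm\Lambda$ at some stagnation point
$y$ \cite{SL}.
\end{enumerate}

\begin{theorem}\label{T1}
Let $\Lambda=2/5$. For every $M\ge1$ and $\epsilon\in(0,1)$ there is $\delta>0$
with the following property. If $\xi_0\in\mathcal U(M,\delta)$ is not
identically zero on the half-axis $\{r=0,\ z\ge-1/2\}$, then for all $t\ge0$ and
$1\le p\le\infty$,
\begin{equation}\label{main}
\|\nabla\omega(t)\|_p\gtrsim e^{((1-1/p)\Lambda-\epsilon)t}.
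\end{equation}
On the axis the rate is sharp:
\begin{equation}\label{axis}
e^{(\Lambda-\epsilon)t}\lesssim\max_{r=0}|\nabla\xi(t)|
\lesssim e^{(\Lambda+\epsilon)t}.
\end{equation}
\end{theorem}

\begin{remark}
The condition on the half-axis defines a relatively open and dense subset of
$\mathcal U(M,\delta)$ in the $C^\infty$ topology. It holds for every
sufficiently fine radial mollification of Hill's vortex. The factor $1-1/p$ is
that of a transition layer of unit area and thickness $e^{-\Lambda t}$.
\end{remark}

The next two theorems concern the setting of \cite{SL}. The first makes no
stability assumption.

\begin{theorem}\label{T2}
Let $u$ be a smooth steady flow on $\T^2$ with vorticity $\Omega$ and maximal
Lyapunov exponent $\Lambda>0$, and let $\epsilon>0$. There are $c>0$ and a
finite-dimensional space $E\subset C^\infty(\T^2)$ with the following property.
For every large $T$ there is $w_0\in E$ with $\|w_0\|_\infty\le e^{-cT}$ such
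that the Euler flow with initial velocity $u+\curl^{-1}w_0$ satisfies
\[
\|\nabla\omega(T)\|_p\ge e^{((1-1/p)\Lambda-\epsilon)T},\qquad1\le p\le\infty .
\]
\end{theorem}

\begin{theorem}\label{T3}
Let $\omega_0=\sum_{k\in\mathbb Z^2\setminus0}\sigma_kg_k
(\cos k\cdot x+\sin k\cdot x)$, where the $g_k$ are independent standard
Gaussian variables and the numbers $\sigma_k>0$ decay faster than any power of
$|k|$. Let $\omega(t)$ be the corresponding solution on $\T^2$. There is $c>0$
such that, for every $\beta>0$ and all large $t$,
\[
\mathbb P\big(\|\nabla\omega(t)\|_2\ge e^{t/4}\big)\ge e^{-t^\beta},
\qquad\mathbb E\|\nabla\omega(t)\|_2\ge e^{ct^2}.
\]
\end{theorem}

\begin{remark}
Rapid growth of the mean square vorticity gradient is the premise of Batchelor's
theory of the enstrophy cascade \cite{B}. Theorem~\ref{T3} proves such growth
for Gaussian ensembles on $\T^2$. The lower bound comes from rare data, so it
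says nothing about a typical realization.
\end{remark}

The main step towards Theorem~\ref{T1} is the following lemma. All lemmas are
proved in the Appendix.

\begin{lemma}\label{frame}
Given $M\ge1$ and $\gamma>0$, there is $\delta>0$ with the following property.
For $\xi_0\in\mathcal U(M,\delta)$ there is a continuous function $q(t)$, affine
between consecutive integers, with $q(0)=0$, such that the field
$U(t,x)=u(t,x+q(t)e)-q'(t)e$ satisfies, for all noninteger $t>0$,
\[
|U_r-V_r|\le\gamma r\quad\text{in }\R^3,\qquad
|U_z-V_z|\le\gamma\quad\text{for }r\le1 .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T1}]
Put $\kappa=\epsilon/10$. By \eqref{Hill} there is $h\in(0,1/4)$ such that
$V_r/r\ge1/5-\kappa$ for $r\le h$ and $|z-1|\le h$. On the axis,
$V_z=(1-z^2)/5$ for $|z|\le1$ and $V_z=-W(1-z^{-3})$ for $z\ge1$. Since $V_z$ is
Lipschitz, there are $m>0$ and $\rho\in(0,h]$ such that, for $r\le\rho$,
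\[
V_z\ge2m\ \text{ if }-\tfrac12\le z\le1-h,\qquad
V_z\le-2m\ \text{ if }z\ge1+h .
\]
Take $\delta$ from Lemma~\ref{frame} with $\gamma=\min(m,\kappa)$. We work in
the moving frame, where $\xi$ is transported by the volume preserving flow
$\varphi_t$ of $U$. Since $|V_r|\le r/5$, every trajectory satisfies
\begin{equation}\label{rup}
|\dot r|\le(\tfrac15+\kappa)r .
\end{equation}

Choose $a\ge-1/2$ with $\theta:=\xi_0(0,0,a)>0$. Choose $b>\max(a,1)$ with
$\xi_0=0$ for $z\ge b$, and put $t_0=(b+2)/m$. A trajectory that starts with
$a\le z\le b$ reaches the slab $|z-1|\le h$ by time $t_0$ and remains there, as
long as it stays in $\{r\le\rho\}$. For such a trajectory,
\begin{equation}\label{rlow}
\dot r\ge(\tfrac15-2\kappa)r,\qquad t\ge t_0 .
\end{equation}
Fix $\rho_0\in(0,\rho]$ such that $\xi_0>2\theta/3$ on $\{r\le\rho_0,\ z=a\}$.
Given $T\ge0$, set
\[
\sigma=\rho_0e^{-(1/5+\kappa)T},\qquad Z=\{r\le\sigma,\ a\le z\le b\},
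\qquad D=\varphi_T(Z).
\]
By \eqref{rup}, trajectories from $Z$ stay in $\{r\le\rho\}$ up to time $T$. By
\eqref{rup} and \eqref{rlow}, $\varphi_T$ maps the lateral surface of $Z$ into
$\{r\ge R\}$, where $R=\rho_0e^{-t_0-3\kappa T}$. Also
\begin{equation}\label{vol}
|D|=|Z|\lesssim e^{-\Lambda T}.
\end{equation}

Let $G$ be a smooth function equal to $0$ on $(-\infty,\theta/3]$ and to $1$ on
$[2\theta/3,\infty)$. For $y\in\R^2$ with $|y|<R$, put
\[
J(y)=\int_\R\one_D(y,z)\,\partial_z\big[G(\xi(T,y,z))\big]\,dz .
\]
The set $\partial D\cap\{r<R\}$ lies in the images of the two bases of $Z$. Near
these images $G(\xi(T))$ is constant, equal to $1$ or to $0$. So the integrand
is continuous on $\{r<R\}$, and $J$ is continuous. The interior of $D$ meets a
vertical line in a union of open intervals, and each interval contributes $0$ or
$\pm1$ to $J(y)$. Hence $J$ is integer valued, and therefore constant. The axis
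meets $D$ in the image of the segment $a\le z\le b$, so $J\equiv J(0)=-1$.

Since $|\nabla\omega|\ge|\partial_z\omega|=r|\partial_z\xi|$, it follows that
\[
\int_D|\nabla\omega(T)|\,dx\ge\frac1{\|G'\|_\infty}\int_{|y|<R}|y|\,dy
\gtrsim e^{-9\kappa T}.
\]
H\"older's inequality and \eqref{vol} give \eqref{main}.

On the axis we have $\nabla\xi=(\partial_z\xi)e$ and, by incompressibility,
$\partial_zU_z=-2\lim_{r\to0}U_r/r$. Thus $|\partial_zU_z|\le\Lambda+2\kappa$
there, which gives the upper bound in \eqref{axis}. On the part of the axis in
the slab, $\partial_zU_z\le-(\Lambda-4\kappa)$. So the image of the segment
$a\le z\le b$ has length $\lesssim e^{-(\Lambda-4\kappa)T}$, and $\xi(T)$
changes by $\theta$ along it. This gives the lower bound.
\end{proof}

We turn to $\T^2$. Let $u$, $\Omega$, $\Lambda$ be as in Theorem~\ref{T2}, and
let $y$ be as in (iv). Write a smooth solution as $\omega=\Omega+w$, with
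velocity $u+v$, where $v=\curl^{-1}w$. Then
$\partial_tw+(u+v)\cdot\nabla w=-v\cdot\nabla\Omega$. Since
$\|v\|_\infty\lesssim\|w\|_4$, for $p\in\{4,\infty\}$ and $t\ge s$ we have
\begin{equation}\label{tr}
\|w(t)\|_p\le\|w(s)\|_p+C_0\int_s^t\|v\|_\infty\,dt',\qquad
\|w(t)\|_p\le e^{C_0(t-s)}\|w(s)\|_p .
\end{equation}
Lebesgue norms of $w$ control no entry of $\nabla v$. We must use the
logarithmic estimate in (iii) instead, and this is why the perturbation in the
next lemma depends on $T$.

\begin{lemma}\label{saddle}
Let $0<\kappa<\Lambda/2$. There are a point $y'\ne y$ and constants
$c_*,C_*,T_*>0$ with the following property. Suppose that $T\ge T_*$,
$\|\nabla w_0\|_\infty\le1$, and $\|w(t)\|_\infty\le T^{-2}$ on $[0,T]$. Put
\[
I=\int_0^Te^{-\Lambda t/2}\|v(t)\|_\infty\,dt,\qquad
H=|w_0(y')-w_0(y)|-C_*\big(I+e^{-\Lambda T/2}\big).
\]
Then $\|\nabla\omega(T)\|_p\ge c_*He^{(1-1/p)(\Lambda-\kappa)T}$ for
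$1\le p\le\infty$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T2}]
Take $y'$ from Lemma~\ref{saddle} with $\kappa=\min(\epsilon,\Lambda)/4$. We
place a narrow bump at $y'$ and correct it so that it excites no rapidly growing
mode.

On mean zero functions in $L^4$, the operator
$Lw=-u\cdot\nabla w-\curl^{-1}w\cdot\nabla\Omega$ is a compact perturbation of
the generator of a group of isometries. Its essential growth bound is therefore
zero. In each half-plane $\re\alpha\ge\mu>0$ its spectrum consists of finitely
many eigenvalues of finite algebraic multiplicity, and the growth bound on the
complementary spectral subspace is less than $\mu$ \cite[\S IV.2, \S V.3]{EN}.
Choose $\mu\in(0,\kappa/2)$ that is not the real part of an eigenvalue. Let $P$
be the spectral projection for $\re\alpha>\mu$, and let $Y$ be its (real) range,
with the $L^4$ norm $|\cdot|$. For some $\nu\in(0,\mu)$,
\[
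\|e^{tL}(1-P)\|\lesssim e^{(\mu-\nu)t},\qquad
\|e^{-tL}P\|\lesssim e^{-(\mu+\nu)t},\qquad t\ge0 .
\]
Fix $\tau$ so large that $S=e^{-\mu\tau}e^{\tau L}|_Y$ satisfies
$\|S^{-1}\|\le1/2$, and
\[
1+C_0\int_0^\tau\|\curl^{-1}e^{tL}(1-P)\|_{L^\infty\to L^\infty}\,dt
\le\tfrac14e^{\mu\tau}.
\]

\begin{lemma}\label{lin}
For every $\gamma>0$ there is $r_0>0$ such that, if $\|w(0)\|_\infty\le r_0$ and
$0\le t\le\tau$, then $\zeta=w(t)-e^{tL}w(0)$ satisfies
$\|\curl^{-1}\zeta\|_\infty+|P\zeta|\le\gamma\|w(0)\|_\infty$.
\end{lemma}

As in Lin's work \cite{L}, we compare with the linear flow only at the level of
velocities, and recover the vorticity from \eqref{tr}. If $C_0\tau\gamma\le1/4$
and $\|w(s)\|_\infty\le r_0$, this gives
\begin{equation}\label{step}
\|w(s+\tau)\|_\infty\le\tfrac12e^{\mu\tau}\|w(s)\|_\infty+C_\tau|Pw(s)|,
\end{equation}
with $C_\tau$ independent of $\gamma$.

Smooth functions are dense, so $P$ has a linear right inverse $Q:Y\to C^\infty$.
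Let $\eta>0$ be small; it is fixed below. Take a smooth mean zero $f$ with
$\|f\|_\infty=f(y')=1$, $f(y)=0$ and $\|f\|_4\le\eta$. Put $E=\R f+QY$ and
$\gamma=\min(\eta/2,1/(4C_0\tau))$. Given $T$, let $\delta=e^{-2\mu T}$ and
$N=\lceil T/\tau\rceil$. For $a\in Y$ with $|a|\le\eta$, consider the solution
with
\[
w_0=\delta\big(f+Q(a-Pf)\big),
\]
and define
\[
a_n=\frac{Pw(n\tau)}{\delta e^{n\mu\tau}},\qquad
b_n=\frac{\|w(n\tau)\|_\infty}{\delta e^{n\mu\tau}},\qquad
d_n=a_{n+1}-Sa_n .
\]
Then $a_0=a$. For small $\eta$ we have $b_0\le2$,
$|w_0(y')-w_0(y)|\ge\delta/2$ and $C_\tau\eta\le1$. Let $T$ be so large that
$2\delta e^{\mu T}\le r_0$. By \eqref{step} and Lemma~\ref{lin}, for $n<N$,
\begin{equation}\label{ind}
b_n\le2,\ |a_n|\le\eta\quad\Longrightarrow\quad b_{n+1}\le2,\ |d_n|\le\eta .
\end{equation}

Let $\pi$ be the radial retraction of $Y$ onto the ball $|a|\le\eta$. The
continuous map $a\mapsto-\sum_{j<N}S^{-j-1}\pi(d_j)$ sends this ball into
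itself. By Brouwer's theorem it has a fixed point. At the fixed point,
\[
b_n\le2,\qquad a_n=-\sum_{j=n}^{N-1}S^{n-j-1}\pi(d_j),\qquad0\le n\le N .
\]
Indeed, this holds for $n=0$. If it holds for some $n<N$, then $|a_n|\le\eta$,
so \eqref{ind} gives $b_{n+1}\le2$ and $\pi(d_n)=d_n$. The formula for
$a_{n+1}=Sa_n+d_n$ follows.

By \eqref{tr}, $\|w(t)\|_\infty\le2e^{C_0\tau}\delta e^{\mu t}$ on $[0,T]$, and
$\|w(t)\|_4\le C\eta\delta e^{C_0t}$. For any $t_1>0$, therefore,
\[
I\le C\delta\big(\eta e^{C_0t_1}+e^{-\Lambda t_1/4}\big),
\]
with $C$ independent of $t_1$, $\eta$, $f$ and $T$. Fix $t_1$, and then $\eta$,
so that $C_*I\le\delta/8$. For large $T$ the hypotheses of Lemma~\ref{saddle}
hold, and $H\ge\delta/4$ because $2\mu<\Lambda/2$. Since
$\kappa+2\mu<\epsilon/2$, the theorem follows, with $c=\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Take $\Omega=\cos x_1+\cos x_2$ and $u=(-\sin x_2,\sin x_1)$, so that
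$\Lambda=1$ and $y=(\pi,0)$. Let $\Pi$ be the projection onto the modes with
$|k|=1$, and suppose $\|w_0\|_\infty\le1$. The quantity
$\|\omega\|_2^2-\|\curl^{-1}\omega\|_2^2$ is conserved, and it lies between
$\frac12\|(1-\Pi)w\|_2^2$ and $\|(1-\Pi)w\|_2^2$. This classical argument gives
$\|(1-\Pi)w(t)\|_2\lesssim\|w_0\|_2$. Every function in the range of $\Pi$ is a
steady state, so
\[
\|\partial_t\Pi\omega\|_2=\|\Pi\dv(\omega\curl^{-1}\omega)\|_2
\lesssim\|(1-\Pi)w\|_2 .
\]
Hence $\|w(t)\|_2\lesssim(1+t)\|w_0\|_2$. Inserting
$\|v\|_\infty\lesssim\|w\|_2^{1/2}\|w\|_\infty^{1/2}$ into \eqref{tr}, we obtain
\begin{equation}\label{poly}
\|w(t)\|_\infty\lesssim(1+t)^3\|w_0\|_\infty,\qquad
I\lesssim\|w_0\|_2^{1/2}\|w_0\|_\infty^{1/2}.
\end{equation}

Take $y'$ from Lemma~\ref{saddle} with $\kappa=1/4$. For small $\eta$, choose a
mean zero trigonometric polynomial $f$ with $\|f\|_\infty\le2$, $\|f\|_2\le\eta$
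and $f(y')-f(y)\ge1$. Let $\delta=T^{-6}$ and $w_0=\delta(f+g)$, where $g$ is
smooth and $\|g\|_{C^1}\le\eta$. By \eqref{poly} we can fix $\eta$ so that, for
all large $T$, Lemma~\ref{saddle} applies with $H\ge\delta/2$. Then
$\|\nabla\omega(T)\|_2\ge e^{T/4}$ for large $T$, uniformly in $g$.

If $\omega(t)$ is a solution, so is $A\omega(At)$. Hence, for $A\ge1$ and large
$T=At$,
\[
\|\omega_0-A(\Omega+\delta f)\|_{C^1}\le\eta\delta
\quad\Longrightarrow\quad\|\nabla\omega(t)\|_2\ge e^{At/4}.
\]
The function $A(\Omega+\delta f)$ involves a fixed finite set of modes, with
coefficients $O(A)$. Shifting the corresponding $g_k$ by a vector $h$ multiplies
the probability of a symmetric event by at least $e^{-|h|^2/2}$. So the event on
the left has probability at least
$e^{-C_1A^2}\,\mathbb P(\|\omega_0\|_{C^1}\le\eta\delta)$.

For each $n$ there is $c_n>0$ such that $\|\omega_0\|_{C^1}\le s$ whenever
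$|g_k|\le c_ns|k|^n$ for all $k$. We have $\mathbb P(|g_k|\le x)\gtrsim x$ for
$x\le1$, and $\mathbb P(|g_k|\le x)\ge1-e^{-x^2/2}$ for $x\ge1$. Only
$O(s^{-2/n})$ indices satisfy $c_ns|k|^n\le1$. By independence,
$-\log\mathbb P(\|\omega_0\|_{C^1}\le s)\lesssim s^{-2/n}\log(1/s)$ for small
$s$. Taking $s=\eta T^{-6}$ and $n$ large, we get, for large $At$,
\[
\mathbb P\big(\|\nabla\omega(t)\|_2\ge e^{At/4}\big)
\ge\exp\big(-C_1A^2-\tfrac12(At)^\beta\big).
\]
The choice $A=1$ gives the first assertion. The choice $A=t/(8C_1)$ and
$\beta=1/2$ gives the second.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{frame}]
Constants here depend only on $M$. Let $\zeta$ be axisymmetric, with
$|\zeta|\le M$ and $\|\zeta\|_1\le\eta\le1$. Let $v$ be the velocity with
vorticity $\zeta\cdot(-x_2,x_1,0)$. Splitting the integral at
$|x-x'|=\eta^{1/3}$ gives
\[
\sup_x\int\frac{|\zeta(x')|}{|x-x'|^2}\,dx'\lesssim\eta^{1/3}.
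\]
We claim that
\begin{equation}\label{BS}
|v|\lesssim\eta^{1/3}\quad\text{for }r\le3,\qquad
|v_r|\lesssim\eta^{1/3}r\quad\text{in }\R^3 .
\end{equation}
We have $|v(x)|\lesssim\int r'|\zeta(x')||x-x'|^{-2}dx'$, and
$r'|x-x'|^{-2}\le1$ when $r\le3$ and $r'\ge6$. This proves the first bound. For
the second, which is the estimate of \cite{SY}, take $x=(r,0,z)$ and
$x^0=(0,0,z)$. Then
\[
v_r(x)=\frac1{4\pi}\int\frac{x_1'(z-z')}{|x-x'|^3}\,\zeta(x')\,dx'.
\]
For $r'\le4r$ the kernel is at most $4r|x-x'|^{-2}$ in absolute value. For
$r'>4r$ we may subtract $x_1'(z-z')|x^0-x'|^{-3}$, because this is odd in $x_1'$
and $\zeta$ is even. In that region $|x_1'|+|z-z'|\lesssim|x-x'|$, and every
point of the segment $[x^0,x]$ is at distance at least $\frac23|x-x'|$ from
$x'$. So the difference of the two kernels is $O(r|x-x'|^{-2})$, and \eqref{BS}
follows.

Take $\delta\le\eta$ and $\tau(t)$ from (ii), with $\tau(0)=0$. Then \eqref{BS}
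applies to $v=u(t)-We-V(\cdot-\tau(t)e)$. It remains to regularize $\tau$. Let
$\chi(r)$ be smooth, equal to $1$ for $r\le2$ and to $0$ for $r\ge3$. For an
integer $n\ge0$ and $n\le t\le n+1$, put
\[
\phi(t,x)=\chi(r)\arctan\big(z-\tau(n)-W(t-n)\big).
\]
Then
\begin{align*}
\frac d{dt}\int\xi\phi\,dx&=\int\xi\,(u-We)\cdot\nabla\phi\,dx\\
&=\int_{B+\tau(t)e}V(x-\tau(t)e)\cdot\nabla\phi\,dx+O(\eta^{1/3}).
\end{align*}
The last integral vanishes, since $V$ is divergence free and tangent to
$\partial B$. On the other hand,
\[
\int\xi\phi\,dx=F\big(\tau(t)-\tau(n)-W(t-n)\big)+O(\eta),\qquad
F(s)=\int_B\arctan(z+s)\,dx .
\]
The function $F$ is odd and increasing, with $F'(0)>0$. For small $\eta$ we
conclude that $|\tau(t)-\tau(n)-W(t-n)|\lesssim\eta^{1/3}$ on $[n,n+1]$.

Let $q$ interpolate the values $\tau(n)$ linearly. Then
$|q'-W|+|q-\tau|\lesssim\eta^{1/3}$. By \eqref{Hill}, both $V_z$ and $V_r/r$ are
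Lipschitz. Together with \eqref{BS}, this proves the lemma once $\eta$ is small
enough.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{saddle}]
As long as $\|v\|_{C^1}\le1$, we have $\|\nabla w(t)\|_\infty\le Ce^{Ct}$. Fact
(iii) with $s=e^{-(C+1)T}$ then gives $\|v\|_{C^1}\lesssim1/T$. By continuity,
this bound holds on all of $[0,T]$ when $T$ is large.

Choose smooth coordinates centered at $y$ in which the local stable and unstable
manifolds are $\{x_1=0\}$ and $\{x_2=0\}$. Fix $h$ so small that on
$K=[-h,h]^2$ the entries of $Du-\operatorname{diag}(\Lambda,-\Lambda)$ are at
most $\kappa/4$ in absolute value. For large $T$ the entries of $Dv$ obey the
same bound. Moreover, $u+v$ points strictly into $K$ on the sides $x_2=\pm h$,
and strictly out of $K$ on the sides $x_1=\pm h$. Put $y'=(0,h/2)$. This point
lies on a stable orbit of $y$, so $\Omega(y')=\Omega(y)$.

Start a trajectory of $u+v$ on the segment $K\cap\{x_2=0\}$, and stop it if it
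reaches a side $x_1=\pm h$. By transversality, its first coordinate at time $T$
depends continuously on the starting point. This coordinate takes the values
$\pm h$. So for each $|s|<h$ there is a trajectory $X$ that stays in $K$ on
$[0,T]$, with $X_2(0)=0$ and $X_1(T)=s$. In the same way there is such a
trajectory $\tilde X$ with $\tilde X_2(0)=h/2$ and $\tilde X_1(T)=s$.

Since $u_1(0,x_2)=0$, we have
$\frac d{dt}|X_1|\ge\frac\Lambda2|X_1|-C\|v\|_\infty$. Hence
$|X_1(0)|\le he^{-\Lambda T/2}+CI$, and likewise for $\tilde X$. Vorticity is
transported and $\|\nabla\omega(0)\|_\infty\lesssim1$, so for a suitable $C_*$,
\[
|\omega(T,\tilde X(T))-\omega(T,X(T))|\ge H .
\]
The difference $d=\tilde X-X$ satisfies, almost everywhere,
\[
\tfrac d{dt}|d_1|\ge\Lambda|d_1|-\tfrac\kappa2(|d_1|+|d_2|),\qquad
\tfrac d{dt}|d_2|\le-\Lambda|d_2|+\tfrac\kappa2(|d_1|+|d_2|).
\]
Thus $|d_1|-|d_2|$ is nondecreasing. As $d_1(T)=0$, we get $|d_1|\le|d_2|$ on
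$[0,T]$, and then $|d_2(T)|\le he^{-(\Lambda-\kappa)T}$. By H\"older's
inequality, the $L^p$ norm of $\partial_2\omega(T)$ on the segment
$K\cap\{x_1=s\}$ is at least $H(he^{-(\Lambda-\kappa)T})^{1/p-1}$. This holds
for every $|s|<h$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lin}]
Constants here may depend on $\tau$. Put $m=\|w(0)\|_\infty$. By \eqref{tr},
$\|\zeta\|_4\lesssim m$. The field $\curl^{-1}\zeta$ solves the linearized Euler
equation with zero initial data and force $-v\cdot\nabla v$. The energy estimate
gives
\[
\|\curl^{-1}\zeta\|_2\lesssim\sup_{t\le\tau}\|v\|_\infty\|\nabla v\|_2
\lesssim m^2 .
\]
The maps $\zeta\mapsto\curl^{-1}\zeta\in L^\infty$ and $\zeta\mapsto P\zeta$ are
compact on $L^4$. A bounded sequence $\zeta_j$ in $L^4$ with
$\|\curl^{-1}\zeta_j\|_2\to0$ tends weakly to zero. Arguing by contradiction, we
find for each $\gamma'>0$ a constant $C'$ such that
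\[
\|\curl^{-1}\zeta\|_\infty+|P\zeta|\le\gamma'\|\zeta\|_4
+C'\|\curl^{-1}\zeta\|_2\lesssim\gamma'm+C'm^2 .
\]
Choose first $\gamma'$ and then $r_0$ small.
\end{proof}

\begin{thebibliography}{AHK}

\bibitem[AHK]{AHK} H. Abidi, T. Hmidi and S. Keraani, \emph{On the global
well-posedness for the axisymmetric Euler equations}, Math. Ann. \textbf{347}
(2010).

\bibitem[AS]{AS} T. Alazard and A. R. Said, \emph{Generic small-scale creation
in the two-dimensional Euler equation}, arXiv:2603.13079.

\bibitem[ABC]{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu,
\emph{Finite-time singularity formation for the three-dimensional Euler
equations}, arXiv:2611.26772.

\bibitem[B]{B} G. K. Batchelor, \emph{Computation of the energy spectrum in
homogeneous two-dimensional turbulence}, Phys. Fluids \textbf{12}, Suppl. II
(1969).

\bibitem[CZ]{CZ} X. Chen and Z. Zhang, \emph{Double exponential growth for the
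Euler equation on the whole plane}, arXiv:2611.11705.

\bibitem[C]{C} K. Choi, \emph{Stability of Hill's spherical vortex}, Comm. Pure
Appl. Math. \textbf{77} (2024).

\bibitem[CJ]{CJ} K. Choi and I.-J. Jeong, \emph{Filamentation near Hill's
vortex}, Comm. Partial Differential Equations \textbf{48} (2023).

\bibitem[D1]{D1} S. Denisov, \emph{Infinite superlinear growth of the gradient
for the two-dimensional Euler equation}, Discrete Contin. Dyn. Syst.
\textbf{23} (2009).

\bibitem[D2]{D2} S. Denisov, \emph{Double exponential growth of the vorticity
gradient for the two-dimensional Euler equation}, Proc. Amer. Math. Soc.
\textbf{143} (2015).

\bibitem[Do]{Do} T. Do, \emph{On vorticity gradient growth for the axisymmetric
3D Euler equations without swirl}, Arch. Ration. Mech. Anal. \textbf{234}
(2019).

\bibitem[EN]{EN} K.-J. Engel and R. Nagel, \emph{One-Parameter Semigroups for
Linear Evolution Equations}, Springer, 2000.

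\bibitem[JYZ]{JYZ} I.-J. Jeong, Y. Yao and T. Zhou, \emph{Superlinear gradient
growth for 2D Euler equation without boundary}, arXiv:2507.15739.

\bibitem[KS]{KS} A. Kiselev and V. \v Sver\'ak, \emph{Small scale creation for
solutions of the incompressible two-dimensional Euler equation}, Ann. of Math.
\textbf{180} (2014).

\bibitem[L]{L} Z. Lin, \emph{Nonlinear instability of ideal plane flows}, Int.
Math. Res. Not. (2004), no.~41.

\bibitem[MB]{MB} A. Majda and A. Bertozzi, \emph{Vorticity and Incompressible
Flow}, Cambridge Univ. Press, 2002.

\bibitem[SY]{SY} T. Shirota and T. Yanagisawa, \emph{Note on global existence
for axially symmetric solutions of the Euler system}, Proc. Japan Acad. Ser. A
\textbf{70} (1994).

\bibitem[SL]{SL} R. Shvidkoy and Y. Latushkin, \emph{The essential spectrum of
the linearized 2D Euler operator is a vertical band}, arXiv:math-ph/0306027.

\bibitem[UY]{UY} M. R. Ukhovskii and V. I. Yudovich, \emph{Axially symmetric
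flows of ideal and viscous fluids filling the whole space}, J. Appl. Math. Mech.
\textbf{32} (1968).

\bibitem[Y]{Y} V. I. Yudovich, \emph{On the loss of smoothness of the solutions
of the Euler equations and the inherent instability of flows of an ideal fluid},
Chaos \textbf{10} (2000).

\bibitem[Z]{Z} A. Zlato\v s, \emph{Exponential growth of the vorticity gradient
for the Euler equation on the torus}, Adv. Math. \textbf{268} (2015).

\end{thebibliography}

\end{document}
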